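\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\oM{{\overline{\mathcal{M}}}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\fN{\mathfrak{N}}
\def\fE{\mathfrak{E}}
\def\fC{\mathfrak{C}}
\def\tX{\widetilde{X}}
\def\vir{\mathrm{vir}}
\def\ev{\mathrm{ev}}
\def\End{\mathrm{End}}
\def\rk{\mathrm{rk}\,}

\title[Gromov-Witten classes are Hodge classes]{Gromov-Witten classes are Hodge classes up to dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Levine and Pandharipande conjectured that the Gromov-Witten classes of every
smooth projective variety are tautological. We prove the Hodge-theoretic
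consequence of this conjecture for all varieties of dimension at most five:
in every genus and with arbitrary insertions, the Gromov-Witten classes are
Hodge classes, and those of odd degree vanish.

The proof combines Fontaine's theorem on Galois representations of conductor
one with a geometric theorem valid in all dimensions. The latter implies that
on a non-uniruled variety of dimension at least three the virtual class of
curves through a general point is zero in every positive genus.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the part of the cohomology of the moduli space of curves
that can be reached by Gromov-Witten theory.

Algebraic models of topological string theory reach only a small part of it.
In the Hodge field theory of Losev, Shadrin, and Shneiberg~\cite{lss} the
correlators are sums over graphs, and the coefficient of a graph is an
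intersection number with a boundary stratum of $\oM_{g,n}$. This is why they
satisfy all tautological relations. The construction is motivated by the
expectation that, in favorable cases, a string theory degenerates to a sum over
graphs, and from the start it keeps track only of the integrals against
tautological classes.

One would like to know whether actual Gromov-Witten theories are of the same
nature. The cohomology of $\oM_{g,n}$ is much larger than its tautological
part. It contains classes of odd degree, holomorphic forms, and
non-tautological algebraic classes~\cite{gp,fp}. The axioms of Gromov-Witten
theory do not exclude them: Pandharipande and Zvonkine~\cite{pz} constructed a
cohomological field theory one of whose values is the holomorphic $11$-form on
$\oM_{1,11}$. Nevertheless, Levine and Pandharipande~\cite{lp} conjectured that
\emph{the Gromov-Witten classes of a smooth projective variety are always
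tautological}. We use the form of the conjecture with arbitrary insertions,
see~\cite{abpz,mr}.

For toric varieties and homogeneous spaces the conjecture follows from
localization~\cite{gp-loc}, and for semisimple theories from Teleman's
classification~\cite{tel}. It was proved for curves by Janda~\cite{jan}, and
for complete intersections in projective space by Arg\"uz, Bousseau,
Pandharipande, and Zvonkine~\cite{abpz}. Maulik and Ranganathan~\cite{mr}
showed that it passes from the strata of a normal crossings degeneration to
the general fiber, which settles many toric complete intersections. Each of
these proofs needs a torus action, semisimplicity, or a degeneration into
simpler pieces. An arbitrary variety may have none of these; for instance, it
may be rigid.

The most visible consequence of the conjecture is a vanishing statement.
Tautological classes have Hodge type $(p,p)$, so every Gromov-Witten class of
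any other type, and in particular every class of odd degree, has to be zero.
This is part of Janda's theorem for curves, and it is pointed out
in~\cite{mr} that in general this vanishing is hard to account for
geometrically.

Our main result is that \emph{this vanishing holds for all smooth projective
varieties of dimension at most five}, in all genera, in all curve classes, and
for all insertions.

The explanation that we find has an arithmetic half and a geometric half. The
stack $\oM_{g,n}$ is smooth and proper over $\Z$, so the Galois
representations in its cohomology have conductor one. This fact has guided
much of the recent work on these cohomology groups~\cite{befa,clp}. A theorem
of Fontaine~\cite{fon} says that such representations are of Tate type if
their Hodge-Tate weights span an interval of length at most $3$. It does not
apply to Gromov-Witten classes directly, since the weights of
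$H^*(X)^{\otimes n}$ spread out as $n$ grows, and since $X$ may have bad
reduction. We get around both difficulties by applying it to a tensor factor
extracted from the cohomology of $X$. This is enough for $\dim X\leq 3$.

The geometric half shows that the extreme part of the Hodge diamond of $X$ does
not enter the Gromov-Witten theory of positive genus. If $X$ is not uniruled
and $\dim X\geq 3$, there are curves of high genus through every point of
$X$, and reducible curves of this kind can move in arbitrarily large virtual
dimension. We prove that, all the same, the virtual class of curves through a
general point vanishes in the Chow group. The same holds for conic bundles
over such varieties. This theorem has no upper bound on the dimension, and it
gains two more dimensions in the main result.

As a consequence, we obtain a system of universal equations in genus two, of
the kind studied in~\cite{lss}, that holds for all targets of dimension at
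most five although the corresponding combination of strata is \emph{not} zero
in cohomology.

We do not prove the full conjecture. There are Hodge classes on $\oM_{g,n}$
that are not tautological, and our argument does not exclude all of them. It
does exclude those that are detected by the criterion of Graber and
Pandharipande~\cite{gp}, that is, by odd classes in a restriction to the
boundary.

\subsection{Organization of the paper}

Section~\ref{sec-GW} fixes the notation. In Section~\ref{sec-results} we state
the theorems and derive their corollaries. The arithmetic half of the proof is
in Section~\ref{sec-galois}. The geometric half occupies
Sections~\ref{sec-lemma}--\ref{sec-support}, and the two are put together in
Section~\ref{sec-final}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Gromov-Witten theory}\label{sec-GW}

Varieties are defined over $\C$ unless another field is named. Cohomology and
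Chow groups have rational coefficients. A Chow class is \emph{supported} on a
closed substack if it is a push-forward from that substack.

\subsection{Gromov-Witten classes}

Let $X$ be a smooth projective variety, $\beta\in H_2(X,\Z)$, and $2g-2+n>0$.
The push-forward of the virtual class $[\oM_{g,n}(X,\beta)]^{\vir}$
of~\cite{beh,bf} to $X^n\times\oM_{g,n}$ defines an algebraic class
\begin{equation}
\Omega_{g,n,\beta}\in H^*(X)^{\otimes n}\otimes H^*(\oM_{g,n}).
\end{equation}
Contracting it with $\gamma_1,\dots,\gamma_n\in H^*(X)$ by the Poincar\'e
pairing, we obtain the \emph{Gromov-Witten classes}
$\Omega_{g,n,\beta}(\gamma_1,\dots,\gamma_n)\in H^*(\oM_{g,n})$. By the
splitting axiom, the restriction of a Gromov-Witten class to a boundary
stratum is a linear combination of tensor products of Gromov-Witten classes.

\subsection{Universal equations}\label{universal}

Following~\cite{lss}, we call a boundary stratum decorated by $\psi$- and
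$\kappa$-classes a $\psi$-$\kappa$-stratum. These strata span the tautological
cohomology. The correlators of $X$ are the integrals of its Gromov-Witten
classes against monomials in the $\psi$-classes of $\oM_{g,n}$.

Let $L$ be a linear combination of $\psi$-$\kappa$-strata in $\oM_{g,n}$, and
let $\mathrm{pr}\colon\oM_{g,n+m}\to\oM_{g,n}$ be the forgetful map. The left
hand sides of the equations
\begin{equation}\label{eq-universal}
\int_{\oM_{g,n+m}}\mathrm{pr}^*L\cdot\prod_{i}\psi_i^{a_i}\cdot
\Omega_{g,n+m,\beta}(\gamma_1,\dots,\gamma_{n+m})=0
\end{equation}
are universal polynomial expressions in correlators, see~\cite[Section~2]{lss}.
We call~\eqref{eq-universal} the \emph{universal equations of $L$}. They hold
trivially if $L$ is a tautological relation, that is, if $L$ is zero in
cohomology.

\subsection{Hodge level}\label{level}

The \emph{level} of a graded rational Hodge structure $V$ is the maximum of
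$|p-q|$ over its non-zero components $V^{p,q}$. Thus $V$ has level $0$ exactly
when it consists of Hodge classes. The cohomology of a smooth projective
variety of dimension $d$ has level at most $d$, with equality only if
$h^{d,0}\neq 0$.

Let $\Omega\in H^*(X)^{\otimes n}\otimes H^*(\oM_{g,n})$ be the class of any
algebraic cycle of pure dimension. Denote by
\begin{equation}
V(\Omega)\subset H^*(X),\qquad N(\Omega)\subset H^*(\oM_{g,n})
\end{equation}
the smallest subspaces such that $\Omega\in V(\Omega)^{\otimes n}\otimes
N(\Omega)$. They are sums of images of algebraic correspondences, so they are
graded Hodge substructures. The space $N(\Omega_{g,n,\beta})$ is the span of
the Gromov-Witten classes.

\subsection{Rational quotient}

Every $X$ has a dense open subset $X^\circ$ with a smooth proper morphism
$X^\circ\to Y^\circ$ such that the fibers are rationally connected and
$Y^\circ$ is not uniruled~\cite[IV.5]{kol}, \cite{ghs}. The birational class of
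$Y^\circ$ is the \emph{rational quotient} of $X$, and we denote its dimension
by $r(X)$. So $r(X)=\dim X$ means that $X$ is not uniruled, and
$r(X)=\dim X-1$ means that the fibers are projective lines.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Hodge classes, support, and universal equations}\label{sec-results}

\subsection{Hodge classes}

\begin{theorem}[Main Theorem]\label{thm-main}
Let $X$ be a smooth projective variety of dimension at most $5$. For all $g$,
$n$, and $\beta$, the Gromov-Witten classes of $X$ are Hodge classes on
$\oM_{g,n}$. Equivalently, for $\gamma_i\in H^{p_i,q_i}(X)$ we have
\begin{equation}
\Omega_{g,n,\beta}(\gamma_1,\dots,\gamma_n)=0\quad\text{unless}\quad
\sum_{i=1}^n p_i=\sum_{i=1}^n q_i.
\end{equation}
In particular, all Gromov-Witten classes of odd degree vanish.
\end{theorem}

The two formulations agree because $\Omega_{g,n,\beta}$ is algebraic, so that
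the class in question has a type $(a,b)$ with $a-b=\sum(p_i-q_i)$.

The Main Theorem follows from two statements that hold in any dimension. The
first one does not use the virtual class.

\begin{theorem}\label{thm-arith}
Let $X$ be a smooth projective variety, and let $\Omega$ be the class of an
algebraic cycle of pure dimension on $X^n\times\oM_{g,n}$. If $V(\Omega)$ has
level at most $3$, then $N(\Omega)$ has level $0$.
\end{theorem}

So the conclusion of the Main Theorem also holds for a variety of any dimension
whose cohomology has level at most $3$. It holds as well for the reduced
virtual classes of K3 surfaces and of abelian surfaces and threefolds.

\subsection{Support of the virtual class}

\begin{theorem}\label{thm-support}
Let $X$ be a smooth projective variety of dimension $d$ with
$r(X)\geq\max(3,d-1)$. For every $g\geq1$ and every $\beta$ there is a closed
subset $Z\subsetneq X$ such that
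\begin{enumerate}
\item every component of $Z$ of dimension $d-1$ is uniruled;
\item for all $n\geq1$, the Chow class $[\oM_{g,n}(X,\beta)]^{\vir}$ is
supported on $\ev_1^{-1}(Z)$.
\end{enumerate}
\end{theorem}

Taking a point outside $Z$, we see that all Gromov-Witten invariants of $X$ of
positive genus with a point insertion vanish, whatever the other insertions
and descendants are. For non-uniruled $X$ the corresponding statement in genus
$0$, with $\beta\neq0$, holds simply because there are no curves to count.

\subsection{Corollaries}

\begin{corollary}
Let $\dim X\leq5$. The restriction of a Gromov-Witten class of $X$ to any
boundary stratum is a sum of tensor products of Hodge classes. Every
Gromov-Witten class of $X$ of homological degree at most $15$ is tautological.
\end{corollary}

\begin{proof}
The first claim follows from the Main Theorem and the splitting axiom. For the
second, the classes of odd degree vanish, and $H_k(\oM_{g,n})$ is tautological
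for all even $k\leq14$ by a theorem of Canning, Larson, and Payne~\cite{clp}.
\end{proof}

\begin{corollary}\label{cor-equation}
There is a linear combination $L$ of $\psi$-$\kappa$-strata in $\oM_{2,20}$
which is not zero in cohomology, and whose universal equations hold for every
smooth projective variety of dimension at most $5$.
\end{corollary}

\begin{proof}
Let $\iota\colon\oM_{1,11}\times\oM_{1,11}\to\oM_{2,20}$ be a gluing map.
Graber and Pandharipande~\cite{gp} found a class in $H^{22}(\oM_{2,20})$ whose
pull-back has a non-zero component in $H^{11}\otimes H^{11}$. By Poincar\'e
duality, $L=\iota_*e$ is non-zero for some $e\in H^{11}\otimes H^{11}$. Every
even class on $\oM_{2,20}$ that is pushed forward from the boundary is
tautological~\cite[Section~5]{pt}, so $L$ is a combination of
$\psi$-$\kappa$-strata.

The class $\mathrm{pr}^*L$ is a sum of push-forwards of classes in
$H^{\mathrm{odd}}\otimes H^{\mathrm{odd}}$ from products of two moduli spaces
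of genus one. By the previous corollary, the remaining factors
in~\eqref{eq-universal} restrict to $H^{\mathrm{even}}\otimes
H^{\mathrm{even}}$. Hence the integral is zero.
\end{proof}

\subsubsection{Organization of the proof}

In Section~\ref{sec-galois} we prove Theorem~\ref{thm-arith}. If $N(\Omega)$
were not of Tate type, its Galois group would have a simple quotient. This
quotient acts projectively on a tensor factor of a piece of $V(\Omega)$. We
lift the projective action to a representation of conductor one, whose weights
are then too close to each other for Fontaine's theorem.

In Section~\ref{sec-lemma} we prove the Main Lemma. It says that if a map of
moduli spaces is surjective on obstructions, then the virtual class of the
source is supported over a subset whose dimension is at most the virtual
dimension of the target.

In Section~\ref{sec-degeneration} we degenerate $X$ so that the negative part
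of the canonical class is moved to the boundary of the main component of the
special fiber. In Section~\ref{sec-support} we specialize the virtual class and
write it as a sum of terms, in each of which the curve has a distinguished
subcurve on the main component. This subcurve has non-negative canonical
degree. With one marked point, it therefore moves in virtual dimension at most
$1$ if its genus is positive. The Main Lemma then gives
Theorem~\ref{thm-support}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Representations of conductor one}\label{sec-galois}

We write $G_K$ for the absolute Galois group of a field $K$. All its
representations are continuous and finite dimensional over $\overline{\Q}_7$.
Each of them is defined over a finite extension of $\Q_7$, and the notions of
$7$-adic Hodge theory refer to the underlying $\Q_7$-representation. By
\emph{weights} we mean Hodge-Tate weights.

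A representation of $G_\Q$ has \emph{conductor one} if it is unramified outside
$7$ and crystalline at $7$. This property is preserved by direct sums, tensor
products, duals, and subquotients.

\subsection{Known results}

We use the following four theorems.

\begin{enumerate}
\item[(A)] The representations $H^k(\oM_{g,n},\Q_7)$ have conductor one, since
$\oM_{g,n}$ is a smooth proper Deligne-Mumford stack over $\Z$.
See~\cite[Proposition~3.1]{be} for the primes other than $7$,
and~\cite[Corollary~3.9]{gkp} for the prime $7$.

\item[(B)] (Fontaine~\cite{fon}.) A $\Q_7$-representation of $G_\Q$ of
conductor one with weights in $[0,3]$ is an iterated extension of powers of
the cyclotomic character.

\item[(C)] (Tate, see~\cite[Section~2.1]{pat}.) Every continuous homomorphism
$G_\Q\to\mathrm{PGL}_m(\overline{\Q}_7)$ lifts to a continuous homomorphism to
$\mathrm{GL}_m(\overline{\Q}_7)$.

\item[(D)] (Di Matteo~\cite{dm}.) If the tensor product of two non-zero
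representations of $G_{\Q_7}$ is crystalline, then each of them becomes
crystalline after a twist by a character.
\end{enumerate}

Twisting and restricting scalars in~(B), we see that \emph{an irreducible
representation of conductor one whose weights lie in an interval of length $3$
is a power of the cyclotomic character}.

\subsection{Lemmas}

\begin{lemma}\label{lem-connected}
The Zariski closure of the image of a representation of conductor one is
connected. Hence it does not change when $G_\Q$ is replaced by an open
subgroup.
\end{lemma}

\begin{proof}
Every algebraic representation of the closure is obtained from the given one
by tensor operations and subquotients, so it has conductor one. This applies to
the regular representation of the group of components. A crystalline
representation with finite image is unramified. So the group of components is
the Galois group of an extension of $\Q$ unramified at all primes, and it is
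trivial by Minkowski's theorem.
\end{proof}

The next lemma is a special case of the lifting technique developed
in~\cite{pat}.

\begin{lemma}\label{lem-lift}
Let $\bar\varrho\colon G_\Q\to\mathrm{PGL}(R)$ be continuous, and suppose that
the representation $\End(R)$ has conductor one. Then $\bar\varrho$ lifts to a
representation of conductor one on $R$.
\end{lemma}

\begin{proof}
Choose a lift $\varrho$ by~(C). For a prime $q\neq7$, the restriction of
$\bar\varrho$ to $G_{\Q_q}$ is unramified. It has an unramified lift, obtained
by lifting the image of Frobenius to $\mathrm{SL}(R)$. Hence there is a
character $\mu_q$ of $G_{\Q_q}$ such that $\varrho\otimes\mu_q^{-1}$ is
unramified. Since $\varrho\otimes\varrho^\vee=\End(R)$ is crystalline, (D)
gives a character $\mu_7$ of $G_{\Q_7}$ such that $\varrho\otimes\mu_7^{-1}$ is
crystalline.

For $q\neq7$ the character $\mu_q$ has finite order on the inertia group $I_q$.
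The image of $\varrho$ has an open normal subgroup without torsion, so $\mu_q$
is trivial on $I_q$ for all but finitely many $q$. By class field theory,
$G_\Q^{\mathrm{ab}}=\prod_q\Z_q^\times$ is the direct product of the inertia
subgroups of the groups $G_{\Q_q}^{\mathrm{ab}}$. Therefore there is a
character $\mu$ of $G_\Q$ that agrees with $\mu_q$ on $I_q$ for every $q$,
including $q=7$. An unramified twist of a crystalline representation is
crystalline, so $\varrho\otimes\mu^{-1}$ is the required lift.
\end{proof}

\begin{proposition}\label{prop-tannaka}
Let $K$ be a number field, and let $U$ be a semisimple representation of $G_K$
that is de Rham at a place above $7$. Suppose that the weights of each
irreducible summand of $U$ at this place lie in an interval of length $3$. Let
$\rho$ be an irreducible representation of conductor one. If $\rho|_{G_K}$
belongs to the tensor category generated by $U$ and $U^\vee$, then $\rho$ is a
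power of the cyclotomic character.
\end{proposition}

\begin{proof}
Let $G$ and $G_U$ be the Zariski closures of the images of $\rho$ and of $U$.
Both are reductive, and $G$ is connected by Lemma~\ref{lem-connected}.
Enlarging $K$, we may assume that $G_U$ is connected too. By the hypothesis and
Lemma~\ref{lem-connected}, there is a surjection $G_U\to G$ compatible with the
homomorphisms from $G_K$.

If $G$ is a torus, then $\rho$ is a character. It has a single weight, and we
are done by~(B).

Otherwise $G$ has a simple quotient $S$ of adjoint type. Let $\widetilde S$ be
the almost simple factor of $G_U$ that maps onto $S$. The kernel of $G_U\to S$
centralizes $\widetilde S$, and together they generate $G_U$. Choose an
irreducible summand $U_1$ of $U$ on which $\widetilde S$ acts non-trivially.
Then
\begin{equation}
U_1=R\otimes R',
\end{equation}
where $\widetilde S$ acts irreducibly on $R$, $\dim R>1$, and the kernel acts
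only on $R'$. The subalgebra $\End(R)\subset\End(U_1)$ is preserved by $G_U$,
which acts on it through a homomorphism $S\to\mathrm{PGL}(R)$.

Now consider the composition $G_\Q\to G\to S\to\mathrm{PGL}(R)$. It is defined
on the whole of $G_\Q$. Being an algebraic representation of $G$, the space
$\End(R)$ has conductor one. By Lemma~\ref{lem-lift}, we obtain a
representation of conductor one on $R$. It is irreducible, because the image of
$G_\Q$ in $S$ is Zariski dense.

The weights of $\End(R)$ are all the differences of two weights of $R$. They
can be computed after restriction to $G_K$, where $\End(R)$ is a
subrepresentation of $\End(U_1)$. So they lie in $[-3,3]$, and the weights of
$R$ lie in an interval of length $3$. By~(B), $\dim R=1$. This is a
contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-arith}}

Spread out $X$ and the cycle to a smooth projective family over a smooth
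connected $\overline{\Q}$-variety. The class $\Omega$ is flat in this family.
So $N(\Omega)$ is constant, and the spaces $V(\Omega)$ form a variation of
Hodge structure, whose Hodge numbers are constant. Passing to a closed fiber,
we may assume that $X$ and the cycle are defined over a number field $K$.

Put $V_7=V(\Omega)\otimes\overline{\Q}_7$ and
$N_7=N(\Omega)\otimes\overline{\Q}_7$. These are graded $G_K$-submodules of the
\'etale cohomology. After enlarging $K$, choose a smooth projective variety
over $K$ that maps onto $\oM_{g,n}$. Pull-back to it is injective on
cohomology, so both $V(\Omega)$ and $N(\Omega)$ are sums of images of
correspondences between smooth projective $K$-varieties. The de Rham comparison
isomorphism~\cite{fal} is compatible with correspondences. Hence the graded
pieces of $V_7$ and $N_7$ are de Rham at the places above $7$. We choose the
sign so that their weights are the indices $p$ of the non-zero components of
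type $(p,q)$ of the corresponding pieces of $V(\Omega)$ and $N(\Omega)$.

By assumption and Hodge symmetry, the weights of each graded piece of $V_7$ lie
in an interval of length $3$. Let $U$ be the sum of the semisimplification of
$V_7$ and the cyclotomic character. Contraction with $\Omega$ maps a Tate twist
of $(V_7^\vee)^{\otimes n}$ onto $N_7$. So every irreducible constituent of
$N_7$ lies in the tensor category generated by $U$ and $U^\vee$.

By~(A) and Lemma~\ref{lem-connected}, the groups $G_K$ and $G_\Q$ have the same
invariant subspaces in $H^k(\oM_{g,n},\overline{\Q}_7)$. Thus each constituent
of $N_7$ in degree $k$ is the restriction of an irreducible representation of
conductor one. By Proposition~\ref{prop-tannaka}, it is a power of the
cyclotomic character. By Deligne's purity theorem, $k$ is even and the
constituent is $\overline{\Q}_7(-k/2)$. So the only weight in degree $k$ is
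$k/2$, which means that $N(\Omega)$ has level $0$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Main Lemma}\label{sec-lemma}

\subsection{Statement}

Consider a commutative square, not necessarily Cartesian,
\begin{equation}\label{square}
\begin{array}{ccc}
P & \stackrel{q}{\longrightarrow} & P'\\
\downarrow & & \downarrow\\
W & \longrightarrow & W'.
\end{array}
\end{equation}
Here $W$ and $W'$ are integral Artin stacks of finite type, and $P$ and $P'$
are proper Deligne-Mumford stacks on which every coherent sheaf is a quotient
of a vector bundle. Suppose that the vertical arrows have perfect relative
obstruction theories. They embed the relative intrinsic normal cones into
vector bundle stacks, $\fC\subset\fE$ and $\fC'\subset\fE'$, and define the
virtual classes of $P$ and $P'$~\cite{bf}.

\begin{lemma}[Main Lemma]\label{main-lemma}
Suppose that the natural morphism $\fC\to q^*\fC'$ extends to a morphism of
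vector bundle stacks $\fE\to q^*\fE'$ that is surjective on obstruction
sheaves. If the virtual dimension of $P'$ is at most $e$, then $[P]^{\vir}$ is
supported on $q^{-1}(\Sigma)$ for some closed substack $\Sigma\subset P'$ of
dimension at most $e$.
\end{lemma}

This is a relative of the cosection localization of Kiem and Li~\cite{kl} and
of Manolache's virtual push-forward~\cite{man-push}. Note that $W$ may be much
larger than $W'$, and that $W\to W'$ need not be flat.

\subsection{A special case}

We first prove the analogous statement for Chern classes.

\begin{lemma}\label{lem-chern}
Let $h\colon T\to T'$ be a morphism of Deligne-Mumford stacks of finite type,
with $T'$ proper. Let $\xi$ be a vector bundle on $T'$. For any Chow class $a$
on $T$, the class $c_k(h^*\xi)\cap a$ is supported on the preimage of a closed
substack of dimension at most $\dim T'-k$.
\end{lemma}

\begin{proof}
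We may assume that $T$ and $T'$ are integral, $a=[T]$, and $h$ is dominant.
There is a projective variety $T''$ with a generically finite surjection onto
$T'$. Replacing it by the closure of a rational section of the flag bundle, we
may assume that $\xi$ has a complete flag on $T''$. Some component of
$T\times_{T'}T''$ is proper, surjective, and generically finite over $T$. By
the projection formula, it is enough to treat the map from this component to
$T''$.

On $T''$, the Chern roots of $\xi$ are differences of very ample classes. So
$c_k(\xi)$ is a linear combination of products $A_1\cdots A_k$ of very ample
classes. The pull-back of such a product, applied to any cycle, is supported on
the preimage of the intersection of general members of $|A_1|,\dots,|A_k|$,
see~\cite[Section~2.3]{ful}. This intersection has dimension $\dim T'-k$ or is
empty.
\end{proof}

\subsection{Proof of Main Lemma}

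We may assume that $P$ and $P'$ are connected. Choose a vector bundle $F'$ with
a smooth surjective linear morphism $F'\to\fE'$. The fiber product
$\fE\times_{q^*\fE'}q^*F'$ is a vector bundle stack; choose a vector bundle $F$
with a smooth surjective linear morphism onto it. Then $F\to\fE$ is smooth and
surjective. By the hypothesis on obstruction sheaves, $F\to q^*F'$ is
surjective. Let $j\colon F_0\to F$ be the inclusion of its kernel.

Let $\mathsf C\subset F$ and $\mathsf C'\subset F'$ be the preimages of $\fC$
and $\fC'$. Then $\mathsf C$ maps to $\mathsf C'$, and
\begin{equation}
\dim\mathsf C'\leq\rk F'+e,\qquad
[P]^{\vir}=0_F^![\mathsf C]=0_{F_0}^!\,j^![\mathsf C].
\end{equation}

The intersection $Q=\mathsf C\cap F_0$ is the preimage of the zero section of
$\mathsf C'$. So the normal cone $\mathsf N$ of $Q$ in $\mathsf C$ is contained
in the pull-back of the normal cone of the zero section of $\mathsf C'$, which
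is $\mathsf C'$ itself. By definition, $j^![\mathsf C]$ is the intersection of
$\mathsf N\subset F'|_Q$ with the zero section. By~\cite[Proposition~3.3]{ful},
it is the push-forward to $Q$ of
\begin{equation}\label{top-chern}
c_{\rk F'}(\xi)\cap[\PP(\mathsf N\oplus1)],
\end{equation}
where $\xi$ is the universal quotient bundle on $\PP(F'\oplus1)$.

Apply Lemma~\ref{lem-chern} to the morphism
$\PP(\mathsf N\oplus1)\to\PP(\mathsf C'\oplus1)$. Its target is proper, of
dimension at most $\rk F'+e$. So~\eqref{top-chern} is supported over a closed
substack of dimension at most $e$. Let $\Sigma$ be the image of this substack
in $P'$. Then $j^![\mathsf C]$ is supported on the restriction of $F_0$ to
$q^{-1}(\Sigma)$, and applying $0_{F_0}^!$ proves the lemma. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Construction of the degeneration}\label{sec-degeneration}

Let $X$, $g$, and $\beta$ be as in Theorem~\ref{thm-support}. Fix an ample
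divisor $A$ on $X$ and a rational number $\varepsilon>0$ such that
\begin{equation}\label{epsilon}
\varepsilon A\cdot\beta<1.
\end{equation}
We abbreviate ``simple normal crossings'' to snc.

\subsection{A birational model}

\begin{lemma}\label{lem-model}
There are smooth projective varieties $\tX$ and $Y$, a birational morphism
$\pi\colon\tX\to X$, a surjective morphism $p\colon\tX\to Y$, and snc divisors
$D\subset\tX$ and $D_Y\subset Y$ with the following properties.
\begin{enumerate}
\item[(a)] $Y$ is not uniruled, $\dim Y\geq3$, and $p(D)\neq Y$. The divisor
$D$ contains $p^{-1}(D_Y)$ and the exceptional locus of $\pi$.
\item[(b)] The map $T_{\tX}(-\log D)\to p^*T_Y(-\log D_Y)$ is surjective.
\item[(c)] $p^*K_Y+\varepsilon\pi^*A$ is numerically the sum of a nef class and
an effective $\Q$-divisor supported in $D$.
\item[(d)] Either $p$ is the identity and all components of $\pi(D)$ are
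uniruled, or the general fiber of $p$ is $\PP^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $X$ is not uniruled. Then $K_X$ is
pseudo-effective~\cite{bdpp}. So $K_X+\varepsilon A$ is big, and it is
$\Q$-linearly equivalent to $K_X+\Delta$ for a klt pair $(X,\Delta)$. For such
a divisor, all components of the stable base locus $B$ are
uniruled~\cite[Theorem~A]{bbp}. Take a multiple of $K_X+\varepsilon A$ whose
base locus is $B$. Let $\pi$ be a log resolution of its base ideal that is an
isomorphism outside $B$. Put $Y=\tX$ and $D=D_Y=\pi^{-1}(B)$. Property~(c)
holds because $K_{\tX}-\pi^*K_X$ is effective and exceptional. The other
properties are clear.

Now suppose that $r(X)=d-1$. Shrinking $Y^\circ$, extend $X^\circ\to Y^\circ$
to a morphism $\hat p\colon\hat X\to\hat Y$ of smooth projective varieties,
with a birational morphism $\hat\pi\colon\hat X\to X$ that is an isomorphism
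over $X^\circ$. Since $X^\circ\to Y^\circ$ is proper,
$\hat p^{-1}(Y^\circ)=X^\circ$. Choose an effective exceptional $\Q$-divisor
$\hat E$ such that $\varepsilon\hat\pi^*A-\hat E$ is ample. Then choose an
ample $\Q$-divisor $A'$ on $\hat Y$ so small that
$\Theta=\varepsilon\hat\pi^*A-\hat E-\hat p^*A'$ is still ample.
By~\cite{bdpp}, $K_{\hat Y}+A'$ is equivalent to an effective $\Q$-divisor
$\Delta$. Hence
\begin{equation}\label{decomposition}
\hat p^*K_{\hat Y}+\varepsilon\hat\pi^*A\equiv\hat p^*\Delta+\hat E+\Theta.
\end{equation}
Shrink $Y^\circ$ once more so that it misses $\Delta$.

Apply the toroidalization theorem~\cite[Theorem~1.1]{adk} to $\hat p$ and the
closed subset $\hat X\setminus X^\circ$. It gives smooth projective
modifications $\tX\to\hat X$ and $Y\to\hat Y$, snc divisors $D'$ and $D_Y$, and
a toroidal morphism $p\colon(\tX,D')\to(Y,D_Y)$ over $\hat p$, such that
$\tX\setminus D'$ embeds in $X^\circ$ as an open subset. Call a divisor in
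$\tX$ vertical if it does not dominate $Y$. Let $D$ be the union of the
vertical components of $D'$. It contains $p^{-1}(D_Y)$.

The exceptional locus of $\pi$ is a divisor contained in $D'$. Its image in $X$
has dimension at most $d-2$, so the part of this image in $X^\circ$ does not
dominate $Y^\circ$. Therefore the exceptional divisor is vertical, and (a)
holds. A toroidal morphism is locally monomial, with a matrix of exponents of
maximal rank. So already the subsheaf $T_{\tX}(-\log D')$ surjects onto
$p^*T_Y(-\log D_Y)$, which proves~(b).

Finally, $K_Y$ is the sum of the pull-back of $K_{\hat Y}$ and the ramification
divisor of $Y\to\hat Y$. The preimage of the latter in $\tX$ is vertical. It
lies in $D'$ because $\tX\setminus D'\to\hat Y$ is smooth. The pull-backs of
$\hat p^*\Delta$ and $\hat E$ are also vertical and lie in $D'$.
So~\eqref{decomposition} implies~(c).
\end{proof}

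\subsection{The family}

We use a version of the deformation to the normal cone, in the spirit
of~\cite{mp}.

\begin{lemma}\label{lem-family}
There are a smooth variety $\cX$ and a projective morphism
$\cX\to X\times\A^1$ that is an isomorphism outside $\pi(D)\times\{0\}$, with
the following properties. The divisor of the coordinate $t$ of $\A^1$ is
\begin{equation}
X_0+a_1X_1+\dots+a_lX_l,\qquad a_i>0,
\end{equation}
and has snc support. The component $X_0$ is $\tX$, and the non-empty
intersections $X_0\cap X_i$, $i\geq1$, are exactly the components of $D$.
\end{lemma}

\begin{proof}
Since $X$ is smooth, there is an effective exceptional divisor on $\tX$ whose
negative is $\pi$-ample. Adding a large multiple of it to $D$, we get an
effective divisor $E$ with support $D$ such that $-E$ is $\pi$-ample. After
replacing $E$ by a multiple, $\tX$ is the blow-up of the ideal
$I=\pi_*\cO(-E)$, and $I\cO_{\tX}=\cO(-E)$.

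Blow up the ideal $(I,t)$ in $X\times\A^1$. The chart that corresponds to a
local section $\varphi$ of $I$ is the spectrum of $\cO_X[I/\varphi][u]$, with
$t=\varphi u$. The union $\mathcal U$ of these charts is the total space of a
line bundle on $\tX$. On $\mathcal U$, the divisor of $t$ is the sum of the
zero section and the pull-back of $E$, so it has snc support. Let $\cX$ be a
log resolution of the blow-up and of the divisor of $t$ that is an isomorphism
over $\mathcal U\cup\{t\neq0\}$, see~\cite[Theorem~10.45]{kol2}. Let $X_0$ be
the zero section of $\mathcal U$.
\end{proof}

Note that the components $X_1,\dots,X_l$ map into $\pi(D)$. Fix an ample line
bundle $\Lambda$ on $Y$. Its pull-back to $\mathcal U$ extends to a line bundle
on $\cX$, which we also denote by $\Lambda$.

\subsection{Stacks of line bundles with sections}\label{fans}

As in logarithmic Gromov-Witten theory~\cite{aw}, we encode divisors by maps to
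quotient stacks. We will need only ordinary stable maps.

Let $\cA$ be the stack that classifies line bundles $L_1,\dots,L_l,\Lambda$
together with sections $s_i$ of $L_i$ and a section $s_0$ of
$\bigotimes L_i^{-a_i}$. It carries the function $t=s_0\prod s_i^{a_i}$. The
divisors $X_i$ and the bundle $\Lambda$ define a morphism $\cX\to\cA$
compatible with $t$.

This morphism is smooth. Indeed, $\cA$ is the product of $B\mathbb G_m$ and the
quotient of $\A^{l+1}$ by an $l$-dimensional torus. Where $t\neq0$, smoothness
means that $dt\neq0$. At a point with $t=0$, the sections $s_i$ that vanish
have independent differentials. The remaining coordinates of $\A^{l+1}$ are
moved independently by the torus, since any $l$ of its $l+1$ weights are
linearly independent.

Similarly, let $D_{Y,1},\dots,D_{Y,m}$ be the components of $D_Y$. Let $\cB$
classify line bundles $M_1,\dots,M_m,\Lambda$ with sections $\sigma_j$ of
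$M_j$. We have a smooth morphism $Y\to\cB$ and an exact sequence
\begin{equation}\label{atiyah}
0\to\cO_Y\to T_{Y/\cB}\to T_Y(-\log D_Y)\to0.
\end{equation}

Write $p^*D_{Y,j}=\sum_{i\geq1}b_{ji}(X_0\cap X_i)$ with $b_{ji}\geq0$. The
formulas
\begin{equation}\label{monomials}
M_j=\bigotimes_{i\geq1}L_i^{b_{ji}},\qquad
\sigma_j=\prod_{i\geq1}s_i^{b_{ji}}
\end{equation}
define a morphism from $\cA_0=\{s_0=0\}$ to $\cB$, and $p\colon X_0\to Y$ lies
over it. The bundle $T_{\cX/\cA}|_{X_0}=T_{X_0/\cA_0}$ is an extension of
$T_{\tX}(-\log D)$ by $\cO$, and the differential of $p$ is the identity on
$\cO$. So by Lemma~\ref{lem-model}(b) we have a surjection
\begin{equation}\label{surjection}
T_{\cX/\cA}|_{X_0}\twoheadrightarrow p^*T_{Y/\cB}.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{thm-support}}\label{sec-support}

Since $g\geq1$, the virtual class of $\oM_{g,n}(X,\beta)$ is the flat pull-back
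of that of $\oM_{g,1}(X,\beta)$. So it is enough to consider $n=1$.

\subsection{Specialization of the virtual class}

Let $\cM$ be the moduli stack of stable maps $f\colon(C,x)\to\cX$ of genus $g$
whose homology class is the image of $\beta$ from the fiber $t=1$. It is proper
over $\A^1$, and its fiber at $t=1$ is $\oM_{g,1}(X,\beta)$. Composition with
$\cX\to X$ and stabilization give a proper morphism
$\mathrm{st}\colon\cM\to\oM_{g,1}(X,\beta)\times\A^1$, compatible with
evaluation at $x$.

Let $\fN$ be the stack of one-pointed prestable curves of genus $g$ with a map
to $\cA$, that is, with line bundles and sections as in Section~\ref{fans}. It
is an Artin stack with affine stabilizers, and $t$ is a function on it. We
replace it by an open substack of finite type containing the image of $\cM$.
Since $\cX\to\cA$ is smooth, the morphism $\phi\colon\cM\to\fN$ has the
standard perfect relative obstruction theory, with deformations and
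obstructions
\begin{equation}
H^0(C,f^*T_{\cX/\cA})\quad\text{and}\quad H^1(C,f^*T_{\cX/\cA}).
\end{equation}
It defines a virtual pull-back $\phi^!$ on the Chow groups of~\cite{kre}, which
commutes with Gysin maps and with projective push-forwards~\cite{man}.

The open substack $\{t\neq0\}$ of $\fN$ is open in
$\mathbb G_m\times\mathfrak{Pic}_{g,1}$, where the Picard stack records
$\Lambda$. Let $\fN^\circ$ be its closure in $\fN$. The Picard stack is smooth
over the stack $\mathfrak M_{g,1}$ of prestable curves, with relative tangent
complex $R\Gamma(C,\cO)[1]$. On the fiber $t=1$, the bundle $T_{\cX/\cA}$ is
the Atiyah extension of $T_X$ by $\cO$. So, by the functoriality of virtual
pull-backs, the restriction of $\phi^![\fN^\circ]$ to $t=1$ is the usual
virtual class.

The restrictions of $\mathrm{st}_*\phi^![\fN^\circ]$ to $t=1$ and to $t=0$ are
equal. Writing the divisor of $t$ on $\fN^\circ$ as a finite sum $\sum m_W[W]$
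of integral substacks, we obtain
\begin{equation}\label{sum}
[\oM_{g,1}(X,\beta)]^{\vir}=\sum_W m_W\,\mathrm{st}_*\phi^![W].
\end{equation}
We will not need to know which substacks $W$ occur.

\subsection{One term}

\begin{proposition}\label{prop-term}
Let $W$ be an integral closed substack of $\{t=0\}\subset\fN$. There is a
closed subset $\Sigma_W\subset Y$, each component of which is uniruled or has
dimension at most $1$, such that $\phi^![W]$ is supported on the locus where
\begin{equation}\label{locus}
f(x)\in X_1\cup\dots\cup X_l\cup p^{-1}\bigl(p(D)\cup\Sigma_W\bigr).
\end{equation}
\end{proposition}

The proof occupies the rest of this subsection.

\subsubsection{The distinguished subcurve}
Let $\Gamma$ be the dual graph of the curve over the geometric generic point of
$W$. The gluing morphism $\prod_v\mathfrak M_{g(v),n(v)}\to\mathfrak M_{g,1}$,
where $v$ runs over the vertices of $\Gamma$, is finite and
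representable~\cite{bs}. Replace $W$ by a reduced component of its base change
that dominates $W$. This multiplies $\phi^![W]$, after push-forward, by a
positive number. Put $P=\cM\times_\fN W$, so that $\phi^![W]=[P]^{\vir}$. We
may assume that $P$ is not empty.

The curve $C$ over $W$ is now glued from families $C_v$ with smooth connected
generic fibers. Their total spaces are integral. Call $v$ \emph{interior} if
none of $s_1,\dots,s_l$ vanishes identically on $C_v$. Since
$s_0\prod s_i^{a_i}=0$, the section $s_0$ is then zero on $C_v$. Thus the maps
in $P$ send an interior $C_v$ to $X_0$, and any other $C_v$ to one of
$X_1,\dots,X_l$.

If the vertex that carries $x$ is not interior, then~\eqref{locus} holds on the
whole of $P$. Otherwise, take the subgraph of $\Gamma$ spanned by the interior
vertices, and its connected component that carries $x$. It defines a family of
connected subcurves $C_0\subset C$ over $W$. Let $g_0$ be their arithmetic
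genus.

For $f\in P$, consider the effective class $\beta_0=f_*[C_0]$ on $X_0=\tX$. We
claim that
\begin{equation}\label{nonnegative}
K_Y\cdot p_*\beta_0\geq0.
\end{equation}
Indeed, for $i\geq1$ the section $s_i$ is non-zero on every component of the
generic fiber of $C_0$. So the total degree of $L_i$ on this fiber is
non-negative. The total degree is the same on all fibers, so $\beta_0$ meets
every component of $D$ non-negatively. Also $\pi^*A\cdot\beta_0\leq
A\cdot\beta$. By Lemma~\ref{lem-model}(c) and~\eqref{epsilon}, the integer
$K_Y\cdot p_*\beta_0$ is greater than $-1$.

\subsubsection{The case $g_0=0$}
Let $k$ be the degree of $\Lambda$ on $C_0$.

If $k>0$, let $\Sigma_W$ be the union of all rational curves in $Y$ of
$\Lambda$-degree at most $k$. It is closed, its components are uniruled, and it
contains $p(f(x))$ for every $f\in P$.

If $k=0$, then $p\circ f$ is constant on $C_0$. Since $g\geq1$, we have
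$C_0\neq C$. So $C_0$ is attached to some $C_v$ that is not interior, and the
node between them maps to $D$. Hence $p(f(x))\in p(D)$.

In both cases~\eqref{locus} holds on the whole of $P$.

\subsubsection{The case $g_0\geq1$}
We construct a square~\eqref{square}. Consider the following condition on a
fiber of $C_0$: the bundle $\Lambda$ has non-negative degree on each component,
and whenever this degree is zero, all the bundles $M_j$ of~\eqref{monomials}
have degree zero on that component. This condition is open, and it holds on the
image of $P$. So we may shrink $W$, without changing $P$ or its virtual class,
and assume that it holds everywhere.

Let $c\colon C_0\to\overline C$ be the stabilization of $(C_0,x)$ with respect
to $\Lambda$. It successively contracts the rational components of
$\Lambda$-degree zero with fewer than three special points. Locally on $W$ it
is the usual stabilization, after auxiliary marked points have been put on the
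components of positive degree; see~\cite{bm}. We have $Rc_*\cO=\cO$, and the
bundles $M_j$ and $\Lambda$ descend to $\overline C$ together with the sections
$\sigma_j$. This gives a morphism from $W$ to the stack $\fN'$ of one-pointed
prestable curves of genus $g_0$ with a map to $\cB$. Let $W'$ be the closure of
its image, with the reduced structure.

At the generic point of $W$, no $\sigma_j$ vanishes on a component of
$\overline C$. On the open substack of $\fN'$ defined by this condition, the
pairs $(M_j,\sigma_j)$ are effective Cartier divisors. Effective Cartier
divisors of degree $k$ on a nodal curve form a scheme of dimension $k$.
Counting the moduli of the pointed curve, of $\Lambda$, and of the divisors, we
get
\begin{equation}\label{dimension}
\dim W'\leq(3g_0-2)+(g_0-1)+D_Y\cdot p_*\beta_0.
\end{equation}

Over $P$, the map $p\circ f|_{C_0}$ factors as $\bar f\circ c$, where
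$\bar f\colon\overline C\to Y$ is a stable map. So we have a morphism
\begin{equation}
q\colon P\to\oM_{g_0,1}(Y)\times_{\fN'}W'
\end{equation}
over $W\to W'$. Let $P'$ be the union of the connected components of the target
that meet the image of $q$. Both $P$ and $P'$ are finite over moduli stacks of
stable maps to projective spaces. So they are proper and have enough vector
bundles.

The morphism $P'\to W'$ has the obstruction theory given by
$H^*(\overline C,\bar f^*T_{Y/\cB})$. By~\eqref{atiyah} and Riemann-Roch, its
rank is $(\dim Y+1)(1-g_0)-(K_Y+D_Y)\cdot p_*\beta_0$.
Adding~\eqref{dimension}, we find that the virtual dimension of $P'$ is at most
\begin{equation}
(3-\dim Y)(g_0-1)-K_Y\cdot p_*\beta_0+1\leq1.
\end{equation}
Here we used $\dim Y\geq3$, $g_0\geq1$, and~\eqref{nonnegative}.

It remains to compare the two obstruction theories. Restriction to $C_0$
and~\eqref{surjection} give a morphism of complexes over $P$,
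\begin{equation}\label{comparison}
R\Gamma(C,f^*T_{\cX/\cA})\to R\Gamma(C_0,c^*\bar f^*T_{Y/\cB})
=R\Gamma(\overline C,\bar f^*T_{Y/\cB}).
\end{equation}
It comes from a surjection of sheaves on a curve, so it is surjective on $H^1$.
Each obstruction theory assigns to a square-zero extension the torsor of local
extensions of the map. A local extension of $f$ over $\cA$ sends $C_0$ to
$X_0$, because $s_0=0$ on $C_0$ over all of $W$. Composing with $p$, we get a
local extension of $\bar f\circ c$ over $\cB$. So~\eqref{comparison} takes the
first torsor to the second, and the morphism $\fE\to q^*\fE'$ that it defines
extends the natural morphism of intrinsic normal cones.

The Main Lemma now gives a closed substack $\Sigma\subset P'$ of dimension at
most $1$ such that $[P]^{\vir}$ is supported on $q^{-1}(\Sigma)$. We take
$\Sigma_W=\ev(\Sigma)$. This proves Proposition~\ref{prop-term}. \qed

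\subsection{End of the proof}

Let $Z_Y$ be the union of $p(D)$ and the sets $\Sigma_W$ for all $W$
in~\eqref{sum}. By Lemma~\ref{lem-model}(a), $Z_Y\neq Y$. Put
$Z=\pi(p^{-1}(Z_Y))$. This is a proper closed subset of $X$ containing
$\pi(D)$. By~\eqref{sum} and Proposition~\ref{prop-term}, the virtual class of
$\oM_{g,1}(X,\beta)$ is supported on $\ev^{-1}(Z)$.

Consider a component of $Z$ of dimension $d-1\geq2$. If $p$ is the identity, it
is a component of $\pi(D)$ or the birational image of a component of some
$\Sigma_W$. In either case it is uniruled. If the general fiber of $p$ is
$\PP^1$, then every point of $\tX$ lies on a limit of general fibers, and hence
on a rational curve contracted by $p$. So $p^{-1}(Z_Y)$ is a union of rational
curves, and all its components are uniruled. Our component is the birational
image of one of them. Theorem~\ref{thm-support} is proved. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

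\section{Proof of Theorem~\ref{thm-main}}\label{sec-final}

\subsection{The level of the insertions}

We pass from the support of a cycle to a bound on the level by the argument of
Bloch and Srinivas~\cite{blsr}.

\begin{proposition}\label{prop-level}
Let $X$ be any smooth projective variety of dimension $d\geq4$, and let
$g\geq1$. Then $V(\Omega_{g,n,\beta})$ has level at most $d-2$.
\end{proposition}

\begin{proof}
We may assume that $n\geq1$. Suppose that $r(X)\leq d-2$, and let $F$ be a
general fiber of $X^\circ\to Y^\circ$. For $k\geq d-1$, the restriction to $F$
of the bundle of $k$-forms on $X$ has a filtration whose quotients are sums of
bundles of $j$-forms on $F$ with $j\geq1$. These have no sections, as $F$ is
rationally connected. So $h^{d,0}=h^{d-1,0}=0$. By Hodge symmetry and Serre
duality, $h^{p,q}=0$ whenever $|p-q|\geq d-1$. Thus the whole of $H^*(X)$ has
level at most $d-2$.

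Suppose that $r(X)\geq d-1$. Then Theorem~\ref{thm-support} applies. Let
$\widetilde Z$ be the disjoint union of resolutions of the components of $Z$.
The class $\Omega_{g,n,\beta}$ is the push-forward of the class of a cycle on
$\widetilde Z\times X^{n-1}\times\oM_{g,n}$. Since it is invariant under
permutations of the marked points, $V(\Omega_{g,n,\beta})$ lies in the image of
the Gysin map $H^*(\widetilde Z)\to H^*(X)$. A component of $\widetilde Z$
either has dimension at most $d-2$, or is uniruled of dimension $d-1$ and so
has $h^{d-1,0}=0$. In both cases its cohomology has level at most $d-2$, and
the Gysin map preserves $p-q$.
\end{proof}

\subsection{Conclusion}

Let $\dim X\leq5$. In genus $0$ all cohomology of $\oM_{0,n}$ is
algebraic~\cite{keel}, and there is nothing to prove. Let $g\geq1$. Then
$V(\Omega_{g,n,\beta})$ has level at most $3$. This is automatic if
$\dim X\leq3$, and follows from Proposition~\ref{prop-level} if $\dim X$ is $4$
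or $5$. By Theorem~\ref{thm-arith}, the span $N(\Omega_{g,n,\beta})$ of the
Gromov-Witten classes has level $0$. This proves the Main Theorem. \qed

\subsubsection{Remark}

The bound on the dimension comes only from the length of the interval in
Fontaine's theorem. If statement~(B) holds for some prime in place of $7$ and
for an interval $[0,w]$ with $w\geq3$, then the same proof gives the Main
Theorem in dimension at most $w+2$. The Fontaine-Mazur and Langlands
conjectures predict~(B) for $w=10$, see~\cite{cl}, which would give dimension
$12$. For $w=11$ it is false, the counterexample being $H^{11}(\oM_{1,11})$.
So another idea is needed to treat all dimensions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
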